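\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{red}{Reduction Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Strong convergence for ascending HNN extensions]{Strong convergence for ascending HNN extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every ascending HNN extension of a finitely generated free group is purely finite field (PFF): it has unitary representations with finite image that converge strongly to the regular representation. The same holds for the mapping torus of any endomorphism of a finitely generated virtually free group. The main step is homological. After a reduction which changes the mapping torus only by finite index, the endomorphism is invertible on all but an arbitrarily small proportion of the first homology of a suitable finite cover.

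We also prove that the mapping torus of any automorphism of a finitely generated virtually special group is PFF. Each of the two results contains the case of automorphisms of free groups, which was asked about by Gao, Kunnawalkam Elayavalli and Mj.
\end{abstract}

\keywords{Strong convergence, purely finite field, ascending HNN extension, mapping torus, virtually special group}
\subjclass[2020]{Primary: 20E06, 46L05. Secondary: 20E26, 20F65, 60B20.}
\maketitle
\tableofcontents

\section{Introduction}

Strong convergence of group representations goes back to Haagerup and Thorbj{\o}rnsen \cite{HT}. They showed that a free group has finite dimensional unitary representations in which the norm of each element of the group algebra tends to its norm in the regular representation. Bordenave and Collins \cite{BC} obtained such representations with finite image, and their theorem led to near optimal spectral gaps for hyperbolic surfaces \cite{HM}. Groups with this finite image property are now called purely finite field (PFF). Louder and Magee \cite{LM} proved that limit groups are PFF. Magee and Thomas \cite{MT} found strongly convergent representations of right-angled Artin groups. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} showed that these can be taken with finite image, so that all virtually special groups are PFF. A PFF group is residually finite, but $\mathrm{SL}_4(\Z)$ shows that the converse fails \cite{MS1}. See \cite{Ma} for a survey.

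Mapping tori are a natural class beyond the virtually special groups. Gao, Kunnawalkam Elayavalli and Mj \cite{GKM} proved PFF for certain linearly growing automorphisms of free groups, including the one defining Gersten's group, and asked whether all free-by-cyclic groups are PFF. The mapping tori of injective endomorphisms, that is, the ascending HNN extensions of free groups, form a larger and harder class. Their residual finiteness is already a substantial theorem of Borisov and Sapir \cite{BS1}. They may contain solvable Baumslag--Solitar groups, and they need not be linear \cite{DS}.

In this paper we prove that the mapping torus of every endomorphism of a finitely generated virtually free group is PFF. We prove the same for every automorphism of a finitely generated virtually special group. The representations are induced from random characters of finite index subgroups of the base group. Such a character is usable only if it is periodic under the endomorphism. For an automorphism this is automatic, and it is enough to bound the period. A non-surjective endomorphism may kill a large part of the homology, even all of it. We get around this by constructing finite covers in which it kills very little (Theorem \ref{homology}), and by showing that a small loss of homology causes only a small error in operator norm.

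Several ingredients come from earlier work. Random signings of graphs were studied by Bilu and Linial \cite{BL}. Mohanty, O'Donnell and Paredes \cite{MOP} showed that they are nearly optimal when short cycles are scarce up to length about $(\log\log N)^2$, where $N$ is the number of vertices; see \cite{OW} for noncommutative polynomials. Our count of paths in Section \ref{paths} adapts the encoding method of \cite{MOP}. The passage from a bound of rapid decay type to a sharp bound is used in \cite{LM} and \cite{MS2}. Finite $p$-quotients are a familiar tool for endomorphisms that are invertible on homology mod $p$ \cite{Bu}. In Section \ref{homproof} we make the endomorphism act on characters as a Galois automorphism, which is an analogue of the Frobenius argument of \cite{BS1}.

Throughout, groups are countable and representations are unitary. A \emph{finite representation} is a finite dimensional one with finite image. A group is \emph{virtually special} if a subgroup of finite index embeds in a finitely generated right-angled Artin group.

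\section{Statement of the PFF property and related results}

Let $\lambda$ denote the left regular representation of a group $\G$. For $z=\sum z_gg\in\C[\G]$ put $|z|=\sum|z_g|g$ and $\|z\|_2=(\sum|z_g|^2)^{1/2}$.

\begin{defn}
$\G$ is \emph{PFF} if it has finite representations $\pi_n$ such that $\|\pi_n(z)\|\to\|\lambda(z)\|$ for all $z\in\C[\G]$, and the normalized trace of $\pi_n(g)$ tends to $0$ for all $g\ne1$. A sequence of representations is \emph{asymptotically tempered} on a subgroup $H$ if $\limsup\|\pi_n(z)\|\le\|\lambda(z)\|$ for all $z\in\C[H]$.
\end{defn}

The trace condition is sometimes omitted from the definition. The next two lemmas are standard.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $(\pi_n)$ is asymptotically tempered on $\G$, then the defining inequality holds for all matrices over $\C[\G]$. The sequence remains asymptotically tempered after tensoring with a fixed finite dimensional representation, or after inducing to a group containing $\G$ with finite index.
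\item Let $K$ be normal in $\G$ with amenable quotient. If a sequence of representations of $\G$ is asymptotically tempered on $K$, then it is so on $\G$.
\item $\G$ is PFF if and only if it is residually finite and has an asymptotically tempered sequence of finite representations. Hence a group with a PFF subgroup of finite index is PFF.
\end{enumerate}
\end{lemma}

\begin{proof}
For a free ultrafilter $\omega$ let $\pi_\omega$ be the ultraproduct representation. Then $\|\pi_\omega(z)\|=\lim_\omega\|\pi_n(z)\|$ for every matrix $z$ over $\C[\G]$. So $(\pi_n)$ is asymptotically tempered exactly when every $\pi_\omega$ is weakly contained in $\lambda$. Now (1) follows from Fell's absorption principle and the continuity of induction. For (2) we have
$$\pi_\omega\prec\pi_\omega\otimes\lambda_{\G/K}\cong\Ind_K^\G(\pi_\omega|_K)\prec\lambda_\G.$$

In (3) the `only if' part is clear. Conversely, take finite quotients $Q_j$ whose kernels decrease to $1$. By (1), if $n_j$ grows fast enough then $\sigma_j=\pi_{n_j}\otimes\lambda_{Q_j}$ is asymptotically tempered. Its normalized trace tends to the canonical trace $\tau$. Therefore $\liminf\|\sigma_j(z)\|\ge\tau((z^*z)^m)^{1/2m}$ for all $m$, and the right side tends to $\|\lambda(z)\|$.
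\end{proof}

If a group has a length function, we write $R(z)$ for the largest length of an element in the support of $z$.

\begin{lemma}\label{power}
Let $H_1,\dots,H_s\le G$ be subgroups with length functions, and let $P$ be a polynomial with nonnegative coefficients. Suppose that for any finitely many nonzero self-adjoint elements $z$ of the algebras $\C[H_i]$ there is one finite representation $\pi$ of $G$ with $\|\pi(z)\|\le P(R(z))\|z\|_2$ for all of them. Then $G$ has a sequence of finite representations that is asymptotically tempered on every $H_i$.
\end{lemma}

\begin{proof}
Enumerate the self-adjoint elements with coefficients in $\Q(\sqrt{-1})$, and let $\pi_n$ work for the first $n$ of them. For any $z\in\C[H_i]$ with such coefficients, apply the bound to $(z^*z)^j$:
$$\limsup_n\|\pi_n(z)\|^{2j}\le P(2jR(z))\|\lambda(z)\|^{2j}.$$
Take $2j$-th roots and let $j\to\infty$. Other $z$ follow by continuity.
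\end{proof}

We now state the results that we quote.

\begin{thm}[{\cite[Theorem 1.1]{BS2}}]\label{bs}
An ascending HNN extension of a finitely generated free group has, for every sufficiently large prime $p$, a subgroup of finite index that is residually a finite $p$-group.
\end{thm}

A finitely generated subgroup $H$ of a free group $F$ is \emph{compressed} if no subgroup of $F$ containing $H$ has smaller rank. Jaikin-Zapirain proved that compressed subgroups are $L^2$-independent. In terms of Fox derivatives this gives the following.

\begin{thm}[{\cite[Corollary 1.2]{JZ}}]\label{jz}
Let $F$ be free on $x_1,\dots,x_r$, and let $\phi$ be an injective endomorphism with compressed image. Then right multiplication by the matrix $J=(\partial\phi(x_i)/\partial x_j)$ is injective on $\ell^2(F)^r$.
\end{thm}

\begin{thm}\label{ltwo}
\begin{enumerate}
\item \cite{Sc} Let $E_1\supset E_2\supset\cdots$ be normal subgroups of $\G$ with trivial intersection and amenable quotients. For an $r\times r$ matrix over $\Z[\G]$, the von Neumann dimension of its kernel on $\ell^2(\G/E_c)^r$ tends to that of its kernel on $\ell^2(\G)^r$.
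\item \cite{Li} If $\Lambda$ is torsion free nilpotent, then every nonzero element of $\C[\Lambda]$ acts injectively on $\ell^2(\Lambda)$.
\end{enumerate}
\end{thm}

The last two facts are needed only for Theorem \ref{special}.

\begin{thm}\label{raag}
\begin{enumerate}
\item \cite{CR} For a finitely generated right-angled Artin group there is a polynomial $P$ such that $\|\lambda(z)\|\le P(R(z))\|z\|_2$ for all $z$, where length is word length.
\item \cite[Lemma 2.3]{GKMP} Let $L\le\G$ be an intersection of finite index subgroups. Given $\delta>0$ and finitely many elements $z$ of the group algebra of $\G*_L(L\times\Z)$, there are a finitely generated virtually free group $\Phi$ and a homomorphism $\alpha:\G*_L(L\times\Z)\to\Phi\times\G$ such that $\|\lambda(\alpha z)\|\le\|\lambda(z)\|+\delta$ for all these $z$.
\end{enumerate}
\end{thm}

\section{Statement of the Reduction Theorem: mapping tori and reduction to the compressed case}

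The \emph{mapping torus} of an endomorphism $\phi$ of a group $H$ is
$$G_\phi=\langle H,t\mid tht^{-1}=\phi(h),\ h\in H\rangle=K\rtimes\langle t\rangle,$$
where $K$ is the direct limit of $H\xrightarrow{\phi}H\xrightarrow{\phi}\cdots$. If $\phi$ is injective, then $K$ is the increasing union of the subgroups $t^{-j}Ht^j$, and $G_\phi$ is an \emph{ascending HNN extension}. Parts (2) and (3) of Lemma \ref{basic} give the following.

\begin{lemma}\label{base}
Let $\phi$ be injective. If $G_\phi$ is residually finite and has a sequence of finite representations that is asymptotically tempered on $H$, then $G_\phi$ is PFF.
\end{lemma}

\begin{defn}
An endomorphism $\phi$ of a finitely generated free group $F$ is \emph{reduced} if it is injective, $\phi(F)$ is compressed in $F$, and $G_\phi$ is residually nilpotent.
\end{defn}

\begin{red}
The mapping torus of any endomorphism of a finitely generated virtually free group has a subgroup of finite index that is the mapping torus of a reduced endomorphism.
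\end{red}

\section{Statements of theorems and proofs of basic results: PFF for mapping tori}

Fix a prime $p$, and let $L_k$ be the kernel of $\GL_2(\Z/p^k)\to\GL_2(\Z/p)$. For a group $\G$ let $V_k(\G)$ be the intersection of the kernels of all homomorphisms $\G\to L_k$, and put
$$W_k(\G)=V_k(\G)^p\,[V_k(\G),V_k(\G)].$$
Every homomorphism $\G\to\G'$ maps $V_k(\G)$ into $V_k(\G')$ and $W_k(\G)$ into $W_k(\G')$.

\begin{lemma}\label{verbal}
If $\G$ is generated by $n$ elements, then $\G/V_k(\G)$ is a $p$-group of order at most $p^{4k^{4n+1}}$. In particular $\G/W_k(\G)$ is a finite $p$-group. If $\G$ is free, there is $c>0$ such that for all $k$ every nontrivial element of $V_k(\G)$ has word length at least $ck$.
\end{lemma}

\begin{proof}
We may assume that $\G$ is free. The quotient embeds in a power of the $p$-group $L_k$. Let $S$ be the polynomial ring over $\Z/p^k$ in $4n$ variables, modulo the monomials of degree $k$. Then $|S|\le p^{k^{4n+1}}$. Send the generators to $1+Y_i\in\GL_2(S)$, where the entries of the $Y_i$ are the variables. Every homomorphism to $L_k$ is a specialization of this one, so $|\G/V_k(\G)|\le|S|^4$.

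Next embed $\G$ in the free group generated by $\left(\begin{smallmatrix}1&p\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\p&1\end{smallmatrix}\right)$. A word of length $\ell$ has entries of size at most $M^\ell$ for a constant $M$. If it is nontrivial and lies in $V_k(\G)$, then $M^\ell+1\ge p^k$.
\end{proof}

A \emph{weight} on $\G$ is a self-adjoint element $a\in\C[\G]$ with nonnegative coefficients. For a subgroup $N$, write $a^m(N)$ for the sum of the coefficients of $a^m$ on $N$. For $\G_0\le\G$ define
$$\varrho(a,\G_0)=\sup_{C\in\mathbb N}\ \limsup_{k\to\infty}\ a^{m}(W_k(\G_0))^{1/m},\qquad m=2k^C.$$
This quantity has two immediate properties:
\begin{equation}\label{rho}
\varrho(a,\G_0)\le\varrho(\alpha a,\G_0'),\qquad\quad\varrho(a^j,\G_0)=\varrho(a,\G_0)^j.
\end{equation}
In the first, $\alpha:\G\to\G'$ is any homomorphism with $\alpha(\G_0)\subset\G'_0$. The second holds because $a^m(N)$ is the $m$-th moment of a self-adjoint operator on $\ell^2(\G/N)$, so $a^m(N)^{1/m}$ is nondecreasing in even $m$.

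The following estimate is proved in Section \ref{paths}.

\begin{prop}\label{count}
Let $\G$ be a direct product of $d$ finitely generated free groups. Let $a$ be a weight supported on elements whose coordinates all have word length at most $R$. Then $\varrho(a,\G)\le(R+1)^{2d}\|a\|_2$.
\end{prop}

Our representations come from the next proposition.

\begin{prop}\label{random}
Let $\phi$ be an endomorphism of a finitely generated group $H$, and let $H_0$ be a normal subgroup of finite index with $\phi(H_0)\subset H_0$. Put $M_k=\bigcup_{j\ge0}\phi^{-j}(W_k(H_0))$. Let $z_1,\dots,z_l\in\C[H]$ be self-adjoint, and suppose that for all $i$ and all $C\in\mathbb N$
$$\limsup_{k\to\infty}|z_i|^m(M_k)^{1/m}<b_i,\qquad m=2k^C.$$
Then $G_\phi$ has a finite representation $\theta$ with $\|\theta(z_i)\|\le b_i$ for all $i$.
\end{prop}

\begin{proof}
The group $P=H/M_k$ is finite and $\phi$ induces an automorphism of it. So $G_\phi$ maps onto $P\rtimes\langle t\rangle$. The image $B$ of $V_k(H_0)$ in $P$ is a normal, $\phi$-invariant, elementary abelian $p$-group. Let $s$ be the order of $\phi$ on $B$. For a character $\chi$ of $B$, extend $\chi$ to $B\times\langle t^s\rangle$ by $\chi(t^s)=1$, and let $\theta_\chi$ be the induced representation of $P\rtimes\langle t\rangle$. It is monomial with $p$-th roots of unity as nonzero entries, so it is finite. Its dimension is $d_k=s[P:B]$.

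We bound $d_k$. Let $H_0$ be generated by $n$ elements and put $N=[H_0:V_k(H_0)]$. Then $\dim B\le nN$. The image of $H_0$ in $P$ is an $n$-generator $p$-group. With $e=|\GL_n(\Fp)|$, the automorphism $\phi^e$ is trivial on its Frattini quotient and hence has $p$-power order on it. So $\phi^e$ is unipotent on $B$, and $s\le epnN$. By Lemma \ref{verbal} we can choose $C$ with $d_k\le\exp(k^{C-1})$ for large $k$.

Choose $\chi$ uniformly at random. For $h\in H$ the expectation of $\Tr\theta_\chi(h)$ is $d_k$ if $h\in M_k$, and $0$ otherwise. With $m=2k^C$ we get
$$\mathbb E\sum_i\frac{\|\theta_\chi(z_i)\|^m}{b_i^m}\le\sum_i\frac{\mathbb E\Tr\theta_\chi(z_i^m)}{b_i^m}\le d_k\sum_i\frac{|z_i|^m(M_k)}{b_i^m}.$$
Since $d_k^{1/m}\to1$, the right side is less than $1$ for large $k$. So some $\chi$ works.
\end{proof}

For a non-surjective endomorphism, $M_k$ can be much larger than $W_k(H_0)$. The next theorem is what controls this loss. The \emph{eventual kernel} of a linear map is the union of the kernels of its powers.

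\begin{thm}\label{homology}
Let $\phi$ be a reduced endomorphism of $F$ and let $\e>0$. There is a normal subgroup $U$ of finite index in $F$, with $\phi^{-1}(U)=U$, such that the eventual kernel of $\phi$ on $H_1(U;\Q)$ has dimension at most $\e[F:U]$.
\end{thm}

We can now state the main result.

\begin{main}
The mapping torus of any endomorphism of a finitely generated virtually free group is PFF. In particular, every ascending HNN extension of a finitely generated free group is PFF.
\end{main}

For automorphisms we can allow much more general base groups.

\begin{thm}\label{special}
The mapping torus of any automorphism of a finitely generated virtually special group is PFF.
\end{thm}

The PFF property passes to subgroups. Its usual operator algebraic consequences (see \cite[Section 1.1]{GKMP}) give the following.

\begin{cor}
Let $G$ be a subgroup of one of the mapping tori in the Main Theorem or Theorem \ref{special}. Then $C^*_r(G)$ is an MF algebra. If $G$ is not amenable, then $\mathrm{Ext}(C_r^*(G))$ is not a group.
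\end{cor}

We have not been able to prove the common generalization of the two theorems.

\medskip\noindent
{\bf Problem.} Is the mapping torus of every endomorphism of a finitely generated virtually special group PFF?

\section{Proof of the Reduction Theorem}

\begin{lemma}\label{sub}
Let $H_0\le H$ and $\phi^m(H_0)\subset H_0$, where $m\ge1$. Then the subgroup of $G_\phi$ generated by $t^m$ and the image of $H_0$ is the mapping torus of $\phi^m|_{H_0}$. It has finite index if $H_0$ has finite index in $H$. It is all of $G_\phi$ if $m=1$ and $\phi(H)\subset H_0$.
\end{lemma}

\begin{proof}
The direct limit of $H_0$ under $\phi^m$ embeds in $K$. Its index is at most $[H:H_0]$, because any finite subset of $K$ comes from one term of the direct system. If $m=1$ and $\phi(H)\subset H_0$, it equals $K$.
\end{proof}

\begin{proof}[Proof of the Reduction Theorem]
First let $G$ be the mapping torus of an endomorphism $\phi$ of a finitely generated free group $F$. Among all such descriptions of $G$, choose one in which $F$ has least rank. If $\phi(F)\le L\le F$, then $G$ is also the mapping torus of $\phi|_L$ by Lemma \ref{sub}, so the rank of $L$ is at least that of $F$. Taking $L=\phi(F)$ and using that $F$ is Hopfian, we see that $\phi$ is injective. It follows also that $\phi(F)$ is compressed. So the first two conditions for being reduced can be arranged without changing $G$.

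A finitely generated virtually free group has a fully invariant free subgroup of finite index. By Lemma \ref{sub} and the previous paragraph, we may therefore assume that the base is a free group $F$ and that $\phi$ is injective. By Theorem \ref{bs}, $G_\phi$ has a residually nilpotent normal subgroup $N$ of finite index. Choose $m\ge1$ with $t^m\in N$. By Lemma \ref{sub}, the group $\langle F\cap N,t^m\rangle\le N$ is a mapping torus of finite index in $G_\phi$. Apply the first paragraph to this group.
\end{proof}

\section{Proofs of Theorem \ref{special} and the Main Theorem}

We begin with automorphisms, for which Theorem \ref{homology} is not needed.

\begin{lemma}\label{virtual}
Let $\Pi$ contain, with finite index, a finite direct product $\Pi_0$ of finitely generated free groups. Then $\varrho(a,\Pi_0)\le\|\lambda(a)\|$ for every weight $a$ on $\Pi$.
\end{lemma}

\begin{proof}
Let $T\ni1$ be a right transversal of $\Pi_0$. Define a weight $b$ on $\Pi_0$ by $b_u=\sum_{s,s'\in T}a_{s^{-1}us'}$. Suppose that $w_1\cdots w_m\in\Pi_0$, and let $s_i\in T$ represent $\Pi_0w_1\cdots w_i$. The elements $s_{i-1}w_is_i^{-1}$ lie in $\Pi_0$ and have the same product as the $w_i$. Hence $a^m(N)\le b^m(N)$ for every $N\le\Pi_0$.

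Now $\|b\|_2\le|T|^2\|a\|_2$, and $R(b)$ is bounded by a linear function of $R(a)$. So Proposition \ref{count} gives $\varrho(a,\Pi_0)\le P(R(a))\|a\|_2$ for a polynomial $P$ independent of $a$. Apply this to $a^j$, use \eqref{rho} and $\|a^j\|_2\le\|\lambda(a)\|^j$, and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{special}]
After passing to a characteristic subgroup of finite index, we may assume that the base $H$ lies in a right-angled Artin group $A$. We give $H$ the word length of $A$. As $H$ is finitely generated and residually finite, $G_\phi=H\rtimes\Z$ is residually finite by Mal'cev's theorem.

Take finitely many nonzero self-adjoint $z\in\C[H]$. We claim that there is a homomorphism $\alpha$ from $A$ to a finite product $\Pi$ of finitely generated virtually free groups such that $\|\lambda(\alpha|z|)\|\le2\|\lambda(|z|)\|$ for all of them. Indeed, removing a vertex of the defining graph gives $A=A'*_L(L\times\Z)$, where $L$ is a retract of $A'$. So for any such product $\Pi'$,
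$$A\times\Pi'=(A'\times\Pi')*_{L\times\Pi'}(L\times\Pi'\times\Z).$$
The amalgamated subgroup is a retract of the finitely generated residually finite group $A'\times\Pi'$, hence an intersection of finite index subgroups. Theorem \ref{raag}(2) lets us replace $A\times\Pi'$ by $A'\times\Pi'\times\Phi$ with an arbitrarily small increase in the norms. Removing the vertices one at a time proves the claim.

Let $\Pi_0\le\Pi$ be a product of free groups of finite index. Let $H_0$ be a characteristic subgroup of finite index in $H$ with $\alpha(H_0)\subset\Pi_0$. By \eqref{rho}, Lemma \ref{virtual} and Theorem \ref{raag}(1),
$$\varrho(|z|,H_0)\le\|\lambda(\alpha|z|)\|\le2P(R(z))\|z\|_2.$$
Since $\phi$ is an automorphism, $M_k=W_k(H_0)$ in Proposition \ref{random}. That proposition gives a finite representation $\theta$ of $G_\phi$ with $\|\theta(z)\|\le3P(R(z))\|z\|_2$ for all our $z$. Lemmas \ref{power} and \ref{base} finish the proof.
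\end{proof}

\begin{proof}[Proof of the Main Theorem]
By the Reduction Theorem and Lemma \ref{basic}(3), we may assume that $\phi$ is a reduced endomorphism of a free group $F$ with basis $x_1,\dots,x_r$. The group $G_\phi$ is residually finite by Theorem \ref{bs}. Fix $\e>0$. We will construct finite representations $\pi_n$ of $G_\phi$ such that
\begin{equation}\label{goal}
\limsup_n\|\pi_n(z)\|\le\|\lambda(z)\|+\e\sum_w|z_w|\,\ell(w)\qquad(z\in\C[F]),
\end{equation}
where $\ell$ is word length. Letting $\e\to0$ and diagonalizing then gives a sequence that is asymptotically tempered on $F$, and Lemma \ref{base} applies.

Take $U$ from Theorem \ref{homology} and put $Q=F/U$. Choose a prime $p$ that does not divide the lowest nonzero coefficient of the characteristic polynomial of $\phi$ on $H_1(U;\Z)$. Then the eventual kernel $Z$ of $\phi$ on $H_1(U;\Fp)$ has dimension at most $\e|Q|$. We use this $p$ to define $V_k$ and $W_k$.

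\medskip\noindent
{\bf Step A. Large subgraphs whose homology survives.}
Let $X$ be the Cayley graph of $Q$, with an edge from $v$ to $vx_i$ for each $v$ and $i$. Then $U=\pi_1(X,1)$, and $H_1(U;\Fp)$ is the space of cycles in $X$. The left action of $Q$ on cycles is induced by conjugation in $F$. It preserves $Z$, because $\phi^j(gug^{-1})$ is a conjugate of $\phi^j(u)$.

Choose a set $D$ of edges such that restriction $Z\to\Fp^D$ is bijective. Then $|D|\le\e|Q|$. Let $Y$ be obtained from $X$ by deleting the edges in $D$. It is connected: otherwise $D$ would contain a cut, and the signed sum of the coordinates across that cut would vanish on $Z$, contradicting surjectivity.

For $g\in Q$ put $H_g=\pi_1(gY,1)\le U$. No nonzero element of $Z$ is supported in $gY$. Therefore
\begin{equation}\label{inj}
\phi^j:H_1(H_g;\Fp)\longrightarrow H_1(U;\Fp)\quad\text{is injective for all }j\ge0.
\end{equation}
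Since $Q$ acts freely on edges, any given edge is missing from $gY$ for at most $\e|Q|$ elements $g$.

\medskip\noindent
{\bf Step B. Representations that are good on every $H_g$.}
Let $G_U=\langle U,t\rangle$ be the mapping torus of $\phi|_U$. We apply Proposition \ref{random} with $H=H_0=U$. First we check that
\begin{equation}\label{meet}
H_g\cap M_k\subset W_k(H_g).
\end{equation}
Let $h_1,\dots,h_l$ be a basis of $H_g$, and let $h=w(h_1,\dots,h_l)$ satisfy $\phi^j(h)\in W_k(U)$. Let $u_1,u_2,\dots$ be a basis of $U$. By \eqref{inj} there is an endomorphism $\beta$ of $U$ that is bijective on $H_1(U;\Fp)$ and has $\beta(u_i)=\phi^j(h_i)$ for $i\le l$. It induces a surjective, hence bijective, endomorphism of the finite $p$-group $U/W_k(U)$. So $w(u_1,\dots,u_l)\in W_k(U)$. Now map $U$ to $H_g$ by sending $u_i$ to $h_i$ for $i\le l$ and to $1$ for $i>l$. This gives $h\in W_k(H_g)$, proving \eqref{meet}.

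Let $z\in\C[H_g]$ be nonzero and self-adjoint, with $R(z)$ measured in the basis of $H_g$. By \eqref{meet} and Proposition \ref{count}, the hypothesis of Proposition \ref{random} holds for $z$ with the bound $2(R(z)+1)^2\|z\|_2$. Lemma \ref{power} now gives finite representations $\theta_n$ of $G_U$ that are asymptotically tempered on all the $H_g$.

\medskip\noindent
{\bf Step C. Averaging over the subgraphs.}
The group $G_U$ is the preimage of $\langle t\rangle$ under $G_\phi\to Q\rtimes\langle t\rangle$. So it has finite index, $G_\phi=G_UF$, and $G_U\cap F=U$. Let $\pi_n$ be the representation of $G_\phi$ induced from $\theta_n$. It is finite. Its restriction to $F$ acts on the vector valued functions $\xi$ on $F$ with $\xi(ux)=\theta_n(u)\xi(x)$ for $u\in U$, by $(\pi_n(w)\xi)(x)=\xi(xw)$.

For $g\in Q$ and $w\in F$, consider the vertices $v\in Q$ such that the path starting at $v$ and labelled by the reduced word $w$ stays in $gY$. Let $P_{g,w}$ be the projection onto the functions supported on the corresponding cosets of $U$. For $z\in\C[F]$ put
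$$T_{n,g}=\sum_wz_wP_{g,w}\pi_n(w).$$
For each vertex $v$ choose $s_v\in F$ labelling a path in $gY$ from $1$ to $v$. In the coordinates $\xi(s_v)$, the operator $T_{n,g}$ is $\theta_n(A)$, where $A$ is the matrix over $\C[H_g]$ with entries
$$A_{v,v'}=\sum z_w\,s_vws_{v'}^{-1}.$$
The sum is over those $w$ whose path from $v$ stays in $gY$ and ends at $v'$.

The component over $gY$ containing $1$ in the Cayley tree of $F$ is a subtree with vertex set $\widetilde Y=\bigsqcup_vH_gs_v$. For $x\in\widetilde Y$, the vertex $xw$ lies in $\widetilde Y$ exactly when the whole geodesic from $x$ to $xw$ lies in this subtree. Consequently the image of $A$ in the right regular representation of $H_g$ is the compression to $\ell^2(\widetilde Y)$ of the image of $z$ in the right regular representation of $F$. Its norm is thus at most $\|\lambda(z)\|$. By Step B and Lemma \ref{basic}(1),
$$\limsup_n\|T_{n,g}\|\le\|\lambda(z)\|\qquad(g\in Q).$$

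Finally, by the last sentence of Step A, the operator $|Q|^{-1}\sum_gP_{g,w}$ acts on each coset as a scalar between $1-\e\ell(w)$ and $1$. Hence
$$\Big\|\pi_n(z)-\frac1{|Q|}\sum_{g\in Q}T_{n,g}\Big\|\le\e\sum_w|z_w|\,\ell(w).$$
This proves \eqref{goal} and the Main Theorem.
\end{proof}

\section{Proof of Theorem \ref{homology}}\label{homproof}

We need finite quotients in which the Fox matrix is invertible in most irreducible representations, and remains so along their entire $\phi$-orbits. We first solve this problem for a single element in the group ring of a nilpotent group.

Let $\Lambda$ be a finitely generated group with a central series $\Lambda=\Lambda_0\supset\dots\supset\Lambda_c=1$ whose factors $A_i=\Lambda_i/\Lambda_{i+1}$ are free abelian. Let $\phi$ be an endomorphism that maps each $\Lambda_i$ into itself and is injective on each $A_i$. A subgroup $N$ of finite index in $\Lambda_i$ is \emph{admissible} if it is normal in $\Lambda$ and $\Lambda_i\cap\phi^{-1}(N)=N$. In that case $\phi$ induces an automorphism of $\Lambda_i/N$. For $y\in\Z[\Lambda_i]$, a finite representation $\sigma$ of $\Lambda_i$ is \emph{$y$-regular} if $\sigma(g\phi^j(y)g^{-1})$ is invertible for all $g\in\Lambda$ and $j\ge0$. This property passes to subrepresentations and direct sums.

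\begin{lemma}\label{nil}
Let $0\ne y\in\Z[\Lambda_i]$ and $\delta>0$. There is an admissible $N\le\Lambda_i$ such that the $y$-regular constituents of the regular representation of $\Lambda_i/N$ account for a fraction at least $1-\delta$ of its dimension.
\end{lemma}

\begin{proof}
We use downward induction on $i$, the case $i=c$ being trivial. Write $\bar x$ for the image in $A_i$ of $x\in\Lambda_i$, and make $A_i$ a totally ordered group. Choose $h$ in the support of $y$ with $\bar h$ maximal. The terms of $y$ with image $\bar h$ add up to $y_0h$, where $0\ne y_0\in\Z[\Lambda_{i+1}]$. Let $N'\le\Lambda_{i+1}$ be given by the induction hypothesis for $y_0$ and $\delta/2$.

The group $\Lambda/N'$ is residually finite and $\Lambda_{i+1}/N'$ is finite. So there is $m\ge1$ with $\Lambda^mN'\cap\Lambda_{i+1}=N'$, where $\Lambda^m$ is the finite index subgroup generated by the $m$-th powers. Put
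$$N''=\{x\in\Lambda_i:\phi^j(x)\in\Lambda^mN'\text{ for some }j\ge0\}.$$
This is an admissible subgroup of $\Lambda_i$, and $N''\cap\Lambda_{i+1}=N'$. Let $\mathcal S$ be the set of $y_0$-regular irreducible representations of $\Lambda_i/N''$. Inducing a $y_0$-regular representation of $\Lambda_{i+1}/N'$ to $\Lambda_i/N''$ gives a $y_0$-regular representation, since its restriction is a sum of conjugates of the original one. So $\mathcal S$ accounts for a fraction at least $1-\delta/2$ of the regular representation of $\Lambda_i/N''$.

Realize each $\sigma\in\mathcal S$ over $\overline\Q$, and put
$$\Delta_\sigma=\det\Big(\sum_xy_x\,\bar x\,\sigma(x)\Big)\in\overline\Q[A_i].$$
The coefficient of $\bar h^{\dim\sigma}$ is $\det\sigma(y_0h)\ne0$, so $\Delta_\sigma\ne0$. For a character $\chi$ of $A_i$ we have $\chi(\Delta_\sigma)=\det(\sigma\otimes\chi)(y)$. Multiplying together all the $\Delta_\sigma$ and their Galois conjugates, we get a nonzero $\Delta\in\Q[A_i]$ divisible by every $\Delta_\sigma$.

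For a large prime $q$ put $B_q=A_i/(\phi-q)A_i$. Its order $|\det(\phi-q)|$ is congruent to $\pm\det\phi\ne0$ modulo $q$, so it is finite and prime to $q$. The endomorphism $\phi$ acts on $B_q$ as multiplication by $q$, which is bijective. Thus for a character $\chi$ of $B_q$, the character $\chi\circ\phi^j=\chi^{q^j}$ is a Galois conjugate of $\chi$. Since $\Delta$ has rational coefficients,
\begin{equation}\label{galois}
\chi(\Delta)\ne0\quad\Longrightarrow\quad(\chi\circ\phi^j)(\Delta)\ne0\ \text{ for all }j\ge0.
\end{equation}

For fixed nonzero $a\in A_i$, the vector $(\phi-q)^{-1}a\in A_i\otimes\Q$ is nonzero and tends to $0$ as $q\to\infty$. So $a$ has nonzero image in $B_q$ for large $q$. This says that the uniform measure on the characters of $B_q$ converges weakly to Haar measure on the torus dual to $A_i$. The zero set of $\Delta$ in this torus is closed and has measure zero. We may therefore fix $q$ so that $\chi(\Delta)\ne0$ for a fraction at least $1-\delta/2$ of the characters of $B_q$.

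Let $\chi$ be such a character and let $\sigma\in\mathcal S$. For $g\in\Lambda$ and $j\ge0$, the representation $\sigma'(x)=\sigma(g\phi^j(x)g^{-1})$ again belongs to $\mathcal S$. Conjugation is trivial on $A_i$, so
$$(\sigma\otimes\chi)(g\phi^j(y)g^{-1})=(\sigma'\otimes(\chi\circ\phi^j))(y).$$
This matrix is invertible by \eqref{galois}. Hence $\sigma\otimes\chi$ is $y$-regular. These representations account for a fraction at least $1-\delta$ of the regular representation of $(\Lambda_i/N'')\times B_q$. Let $N$ be the kernel of the map from $\Lambda_i$ to this product. It is admissible, and the regular representation of the product restricts to a multiple of the regular representation of $\Lambda_i/N$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homology}]
Let $F$ have basis $x_1,\dots,x_r$, where we may assume $r\ge1$, and let $J$ be the Fox matrix of $\phi$. With $\gamma_c$ denoting the lower central series, put
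$$E_c=\{x\in F:\phi^j(x)\in\gamma_{c+1}(F)\text{ for some }j\ge0\}.$$
Since $F/\gamma_{c+1}(F)$ is torsion free nilpotent, so is $F/E_c$. The induced endomorphism of $F/E_c$ is injective, and $[F,E_c]\subset E_{c+1}$. Also $E_c\subset\gamma_{c+1}(G_\phi)$, and $G_\phi$ is residually nilpotent, so $\bigcap_cE_c=1$.

By Theorems \ref{jz} and \ref{ltwo}(1), we can fix $c$ such that the kernel of $J$ on $\ell^2(\Lambda)^r$ has dimension less than $1$, where $\Lambda=F/E_c$. No nonzero row $v\in\Z[\Lambda]^r$ satisfies $vJ=0$. Otherwise $\xi\mapsto\xi v$ would embed $\ell^2(\Lambda)$ in this kernel, by Theorem \ref{ltwo}(2). The ring $\Z[\Lambda]$ is an Ore domain, so $J$ is invertible over its division ring of fractions. Clearing denominators gives a matrix $J'$ over $\Z[\Lambda]$ and a nonzero $y\in\Z[\Lambda]$ with $J'J=y\cdot1_r$.

Apply Lemma \ref{nil} to the series $\Lambda_i=E_i/E_c$, with $i=0$ and $\delta=\e/r$. Let $U$ be the preimage in $F$ of the resulting subgroup, and put $Q=F/U$. Then $\phi^{-1}(U)=U$. Let $I\subset\C[Q]$ be the sum of the matrix blocks belonging to $y$-regular irreducible representations. It has codimension at most $\e|Q|/r$. The automorphism $\phi$ of $Q$ permutes these blocks. The element $y$ is invertible in each of them, and therefore so is the matrix $J$.

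Fox derivatives embed $H_1(U;\C)$ in $\C[Q]^r$. By the chain rule, the action of $\phi$ on $H_1(U;\C)$ is the restriction of the linear map $v\mapsto\phi(v)J$. This map is bijective on the invariant subspace $I^r$. Its eventual kernel therefore has dimension at most the codimension of $I^r$, which is at most $\e|Q|$.
\end{proof}

\section{On closed paths in graphs of large girth}\label{paths}

It remains to prove Proposition \ref{count}. Two paths in graphs have the same \emph{type} if some isomorphism between the subgraphs they traverse carries one path to the other.

\begin{lemma}\label{types}
Let $n\ge1$ and $h\ge\log(n+2)$ be integers. The non-backtracking paths of length at most $n$ in graphs of girth greater than $2h$ have at most $(2n+2)^{2s}$ types, where $s=4+7(n+1)\log(n+2)/h$.
\end{lemma}

\begin{proof}
Let $X$ be the subgraph traversed by such a path. We first bound its first Betti number $\beta$. Define $\eta$ by $(1+\eta)^h=n+2$, so that $\eta\le2\log(n+2)/h$. Let $b_i$ be the number of vertices in the ball of radius $i$ about some vertex. As $b_h\le n+1$, there is $i<h$ with $b_{i+1}\le(1+\eta)b_i$. By the girth assumption the edges meeting the ball of radius $i$ form a tree, so there are fewer than $(1+\eta)b_i$ of them. Delete the ball and these edges, and repeat. We find that $X$ has at most $1+\eta$ times as many edges as vertices. Hence $\beta\le\eta(n+1)+1$.

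Call a step of the path \emph{fresh} if it reaches a new vertex, \emph{closing} if it uses a new edge to reach a previously visited vertex, and \emph{old} otherwise. There are exactly $\beta$ closing steps. An old step cannot follow a fresh one, since the path does not backtrack. So there are at most $\beta$ maximal runs of old steps.

Cut the path at both ends of each closing step, at the end of each maximal run of old steps, and at all times divisible by $h$. This produces at most $3\beta+n/h+1\le s$ segments, each consisting of steps of one kind. Number the vertices in order of discovery. For each segment record its kind, its length and the number of its last vertex. These data determine the type. This is clear for fresh and closing segments. An old segment is the unique non-backtracking path of length at most $h$ between its endpoints in the graph already discovered. Allowing for a blank record, there are at most $3n(n+1)+1\le(2n+2)^2$ possible records for each segment.
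\end{proof}

We also use a case of Finner's inequality \cite{Fi}. Consider finitely many variables, each ranging over a finite set. Let $f_i\ge0$ be a function of the variables in a set $S_i$, and suppose that every variable belongs to at least two of the $S_i$. Then
\begin{equation}\label{finner}
\sum\prod_if_i\le\prod_i\|f_i\|_2,
\end{equation}
where the sum is over all variables and the norm of $f_i$ is taken over those in $S_i$. To see this, sum out one variable at a time, using H\"older's inequality and $\|\cdot\|_q\le\|\cdot\|_2$ for $q\ge2$.

\begin{proof}[Proof of Proposition \ref{count}]
We may assume $R\ge1$. Fix $C$, and put $m=2k^C$ and $n=mR$. By Lemma \ref{verbal}, for each free factor $F$ of the product $\G$, the Cayley graph of $F/V_k(F)$ has girth greater than $2h$, where $h$ is an integer growing linearly in $k$. Take $k$ so large that $h\ge\max(R,\log(n+2))$. Let $T_k$ be the bound of Lemma \ref{types}. Since $\log n=O(\log k)$, we have $T_k^{1/m}\to1$.

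The number $a^m(W_k(\G))$ is the sum of $a_{w_1}\cdots a_{w_m}$ over all sequences in the support of $a$ with product in $W_k(\G)$. Take such a sequence and fix one factor $F$. Write the $F$-coordinates of $w_1,\dots,w_m$ as reduced words, concatenate them, and reduce from left to right. When the $i$-th word is appended, its first $c_i\le R$ letters cancel against letters of earlier words. The surviving letters spell a reduced word in $W_k(F)$. This word labels a closed non-backtracking path from the identity in the Cayley graph of $F/V_k(F)$, and the path is null-homologous mod $p$. In particular it traverses no edge exactly once.

Partition the letter positions into blocks. Each cancelling pair is a block, and the surviving positions that traverse a given edge form a block. Every block has at least two positions. No two of them lie in the same word, because the surviving part of a word is a non-backtracking path shorter than the girth. Within a block all letters are equal or inverse to one another.

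The \emph{pattern} of the sequence consists of the following data for each of the $d$ factors: the $m$ word lengths, the $m$ numbers $c_i$, and the type of the path. There are at most $(R+1)^{2dm}T_k^d$ patterns. A pattern determines the blocks and the relative signs of the letters in each block.

Fix a pattern, and introduce one variable for each block, namely its first letter. A sequence with this pattern is determined by the values of the variables. Let $f_i$ be the following function of the variables whose blocks meet $w_i$. It equals $a_{w}$ if they spell the $d$ reduced coordinates of an element $w$, and it equals $0$ if some coordinate word is not reduced. Then $\|f_i\|_2\le\|a\|_2$, and every variable occurs in at least two of the $f_i$. By \eqref{finner}, the sequences with this pattern contribute at most $\|a\|_2^m$. Therefore
$$a^m(W_k(\G))^{1/m}\le(R+1)^{2d}\,T_k^{d/m}\,\|a\|_2.$$
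Letting $k\to\infty$ proves the proposition.
\end{proof}

\section{Examples of mapping tori}

\begin{exm}
The group $\langle a,b,t\mid tat^{-1}=a^2,\ tbt^{-1}=b^2\rangle$ is not linear \cite{DS}. It is PFF by the Main Theorem.
\end{exm}

\begin{exm}
Let $\phi(a)=a^2$ and $\phi(b)=[a,b]$. The two images do not commute, so $\phi$ is injective, although it is not injective on homology. The group $G_\phi$ contains $\mathrm{BS}(1,2)$. Hence no subgroup of finite index embeds in a right-angled Artin group or in a free-by-cyclic group. The Main Theorem shows that $G_\phi$ is PFF.

At the extreme, suppose that $\phi$ is injective and $\phi(F)\subset[F,F]$. Then every solvable quotient of $G_\phi$ is cyclic \cite{BS2}, and $F$ has no nontrivial periodic character. The characters used in our proof appear only after passing to subgroups of finite index.
\end{exm}

\begin{exm}
Theorem \ref{homology} fails without compression. Let $F$ have rank $3$, and let $\phi$ embed it in $\langle x_1,x_2\rangle$. Suppose that $U$ is normal of index $N$ and $\phi^{-1}(U)=U$. Then $U$ has rank $2N+1$, while $\phi(U)$ lies in $U\cap\langle x_1,x_2\rangle$, which has rank $N+1$. So the kernel of $\phi$ on $H_1(U;\Q)$ has dimension at least $N$.
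\end{exm}

\begin{exm}
Theorem \ref{special} applies to every automorphism of a finitely generated right-angled Artin group, a finitely generated Coxeter group, or a cubulated hyperbolic group, since all these groups are virtually special (see \cite[Section 2]{Ma} for references). The mapping torus itself need not be virtually special, as Gersten's group shows.
\end{exm}

\end{document}
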